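\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{qstn}[thm]{Question}
\newtheorem*{notation}{Notation}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\prob}{\mathbb{P}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{The optimal small ball exponent for norms in Gauss space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $Z$ be a standard Gaussian vector in $\R^n$. We show that, after a linear change of variables, every norm on $\R^n$ satisfies
\[
\prob\{\|Z\|\le\delta\,\E\|Z\|\}\le\exp\big(-c_\eps\,n^{1-(1+\eps)\delta^2}\big),\qquad 0<\delta\le1-\eps,
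\]
for every $\eps\in(0,1)$, where $c_\eps>0$ depends on $\eps$ alone. The exponent $1-\delta^2$ is that of the cube. Paouris, Tikhomirov, and Valettas obtained the exponent $1-C\delta^2$ for unconditional norms and $\frac14-C\delta^2$ in general. Following an idea of Aishwarya and Li, we drive two random vectors by a single Gaussian source. One is a Brenier image lying in a dilate of the unit ball, and the other lies in the dual ball. As an application, we obtain a one-sided Dvoretzky theorem for subspaces of dimension $n^{1-\theta}$.
\end{abstract}

\maketitle

\section{Introduction and Main Results}

Let $Z$ be a random vector with the standard Gaussian distribution $\gamma$ on $\R^n$, and let $\|\cdot\|$ be a norm with mean $M=\E\|Z\|$. The small ball problem asks for upper bounds on $\prob\{\|Z\|\le\delta M\}$ when $\delta<1$. Lata\l a and Oleszkiewicz \cite{LO} gave a bound with exponent of order $M^2/b^2$, where $b$ is the Lipschitz constant of the norm. Klartag and Vershynin \cite{KV} showed that such bounds control the diameter of random sections of the unit ball. Later, Paouris and Valettas \cite{PV} replaced $b^2$ by the variance of $\|Z\|$. For the norm $\|\cdot\|_\infty$, these two exponents have order $\log n$ and $\log^2n$. The truth is much larger: independence of the coordinates gives, for fixed $\delta\in(0,1)$,
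\begin{equation}\label{eq:cube}
\prob\{\|Z\|_\infty\le\delta\,\E\|Z\|_\infty\}=\exp\big(-n^{1-\delta^2+o(1)}\big).
\end{equation}

No estimate of this kind holds for all norms, since a norm can be arbitrarily close to $|x_1|$. One must first choose a \emph{position}, that is, pass to $\|A\,\cdot\|$ for an invertible matrix $A$. Paouris, Tikhomirov, and Valettas \cite{PTV} proved the bound $\exp(-cn^{1-C\delta^2})$ for suitably positioned $1$-unconditional norms. For general norms they obtained $\exp(-cn^{1/4-C\delta^2})$. Their work leaves the following problem open.

\begin{qstn}\label{q:main}
Are there universal constants $c,C>0$ such that every norm on $\R^n$ has a position in which
\[
\prob\{\|Z\|\le\delta M\}\le\exp\big(-c\,n^{1-C\delta^2}\big)\qquad\text{for all }0<\delta\le\tfrac12\,?
\]
If so, how small can $C$ be?
\end{qstn}

We show that every $C>1$ is admissible, and that no $C<1$ is. The position we use is a classical one.

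\begin{notation}
We write $|\cdot|$ for the Euclidean norm, $\|\cdot\|_*$ for the dual of $\|\cdot\|$, and $\preceq$ for the positive semidefinite order.
\end{notation}

\begin{definition}
A norm $f=\|\cdot\|$ is in \emph{minimal position} if
\begin{equation}\label{eq:position}
\E\,[\nabla f(Z)\otimes Z]=\frac Mn\,I.
\end{equation}
\end{definition}

Every norm can be brought into this position. Indeed, $A\mapsto\E\|AZ\|$ is coercive on $SL_n(\R)$, so it has a minimiser. If the identity is a minimiser, then $\E\langle\nabla f(Z),SZ\rangle=0$ for every traceless $S$, which gives \eqref{eq:position}. This is the minimal mean width position of the dual ball \cite{GM}. By symmetry, $\|\cdot\|_\infty$ satisfies \eqref{eq:position}.

Our approach starts from the proof of the Gaussian dimensional Brunn--Minkowski inequality by Aishwarya and Li \cite{AL}. They replace convex bodies by \emph{strongly log-concave} random vectors, that is, vectors with a log-concave density relative to $\gamma$. They then couple two such vectors by writing each as the gradient of a convex function, evaluated at the same Gaussian vector. All estimates are made at this common source, where the Jacobians are symmetric, Caffarelli's contraction theorem bounds them, and the Gaussian Poincar\'e inequality is available. We apply this idea to a pair of vectors lying in mutually dual balls. The first result is stated in the same language.

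\begin{thm}\label{thm:slc}
For every $\eps\in(0,1)$ there is $c_\eps>0$ with the following property. Let $\|\cdot\|$ be a norm on $\R^n$ in minimal position, and let $0<\delta\le1-\eps$. If $X$ is even and strongly log-concave, and $\E\|X\|\le\delta M$, then
\[
n-\E|X|^2\ge c_\eps\,n^{1-(1+\eps)\delta^2}.
\]
\end{thm}

When $X$ is a Gaussian vector conditioned to lie in a convex body, the left-hand side is the logarithmic derivative of the Gaussian measure of that body under dilation. Integration gives the main result.

\begin{thm}\label{thm:main}
For every $\eps\in(0,1)$ there is $c_\eps>0$ with the following property. Let $\|\cdot\|$ be a norm on $\R^n$ in minimal position, let $0<\delta\le1-\eps$, and put $d=c_\eps n^{1-(1+\eps)\delta^2}$. Then
\begin{equation}\label{eq:decay}
\prob\{\|Z\|\le u\delta M\}\le u^{d}\;\prob\{\|Z\|\le\delta M\}\qquad\text{for all }0<u\le1,
\end{equation}
and
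\begin{equation}\label{eq:main}
\prob\{\|Z\|\le\delta M\}\le e^{-d}.
\end{equation}
\end{thm}

\begin{rem}
The theorem has content at all small radii. Taking $\eps=\frac12$ and $\delta=1/(2\sqrt{\log(en)})$ in \eqref{eq:decay} gives $\prob\{\|Z\|\le u\delta M\}\le u^{cn}$ with a universal $c>0$. On the other hand, our $c_\eps$ decays very quickly as $\eps\to0$, and we claim nothing about deviations of relative size $o(1)$.
\end{rem}

By \eqref{eq:cube}, the exponent $1-\delta^2$ is optimal for the minimal position, at every fixed $\delta\in(0,1)$. The next statement shows that no other position can improve the constant in front of $\delta^2$.

\begin{prop}\label{prop:sharp}
Fix $\delta\in(0,1)$. As $n\to\infty$, uniformly over invertible matrices $A$,
\[
\prob\{\|AZ\|_\infty\le\delta\,\E\|AZ\|_\infty\}\ge\exp\big(-n^{\frac1{1+\delta^2}+o(1)}\big).
\]
\end{prop}

If $C<1$, then $\frac1{1+\delta^2}<1-C\delta^2$ for small $\delta$. Thus the infimum of the admissible constants in Question \ref{q:main} is exactly $1$.

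We now describe the coupling. The first vector is $X=T(Z)$, where $T$ is the Brenier map, as in \cite{AL}. The second should lie in the dual ball, be well correlated with $Z$, and have small Euclidean length. The vector $\nabla f(Z)$ has the first two properties. Smoothing $f$ shortens its gradient, at the price of some correlation, and the following theorem quantifies this trade.

\begin{thm}\label{thm:coupling}
For every $\eps\in(0,\frac12]$ there is $A_\eps<\infty$ with the following property. Let $\|\cdot\|$ be a norm on $\R^n$ in minimal position, and let $0<t\le1-\eps$. Then there is a joint distribution $(Z,\xi)$, with $Z$ standard Gaussian and $\|\xi\|_*\le1$, such that
\[
\E\langle\xi,Z\rangle\ge(1-\eps)\sqrt t\,M,\qquad \E|\xi|^2\le A_\eps\,t\,n^{(1+\eps)t-1}M^2.
\]
\end{thm}

The vector $\xi$ is the gradient of a smoothing of $f$, and its Jacobian evolves as a positive matrix-valued martingale. If these matrices commuted, a scalar entropy estimate would control the growth of their eigenvalues. In general, the rotation of eigenvectors can create large eigenvalues out of small ones. We deal with this by revealing the Gaussian source only in those directions where the Jacobian is currently small. The symmetry of the third derivatives of $f$ then makes the harmful terms negligible.

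Theorem \ref{thm:coupling} also has a geometric consequence.

\begin{cor}\label{cor:sections}
Fix $\theta\in(0,1)$ and $0<\beta<\sqrt\theta$. Let $\|\cdot\|$ be a norm on $\R^n$ in minimal position, and let $E$ be a uniformly random subspace of dimension $\lfloor n^{1-\theta}\rfloor$. Then
\[
\|x\|\ge\beta\,\frac M{\sqrt n}\,|x|\qquad\text{for all }x\in E,
\]
with probability tending to $1$ as $n\to\infty$, uniformly over the norm.
\end{cor}

\subsection{Related work}
The closest work is \cite{PTV}, which combines hypercontractivity with Gaussian smoothing of the norm. The idea of smoothing in order to shorten the gradient is theirs. Two recent papers treat neighbouring questions. Paouris and Pathak \cite{PP} prove optimal mean width and metric entropy estimates for convex bodies, and Mourtada \cite{Mou} gives a quantitative characterisation of Gaussian small ball probabilities. To the best of our knowledge, \eqref{eq:main} was not known for general norms with any constant in place of $1+\eps$, and the constant $1$ is new even for unconditional norms.

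Several tools below have precedents. Steering a martingale by a matrix-valued control goes back to Eldan's stochastic localisation \cite{Eld} and to the walk of Lovett and Meka \cite{LM}. Spectral potentials combined with the symmetry of a $3$-tensor appear in the works of Chen \cite{Chen} and Guan \cite{Guan}. Proposition \ref{prop:fisher} is a matrix version of the reverse local logarithmic Sobolev inequality \cite[Section 5.5]{BGL}; see \cite{CT} for matrix entropies. Finally, \eqref{eq:main} alone could also be deduced from Theorem \ref{thm:coupling} by Talagrand's transport inequality \cite{Tal}. The contraction argument of \cite{AL} gives Theorem \ref{thm:slc} and the decay rate \eqref{eq:decay} as well.

\subsection{Organisation of the paper}
Section \ref{sec:prelim} contains three estimates, concerning the Brenier map, the smoothed norm, and a cutoff function. Section \ref{sec:proofs} begins with the proof of Theorem \ref{thm:coupling} and then treats the remaining statements.

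\section{Preliminaries}\label{sec:prelim}

Let $X$ be strongly log-concave. By the theorems of Brenier and Caffarelli \cite{Caf}, there is a $1$-Lipschitz map $T$, the gradient of a convex function, such that $T(Z)$ has the distribution of $X$. In particular, $0\preceq\nabla T\preceq I$ almost everywhere. As in \cite{AL}, we combine this bound with the Poincar\'e inequality for $Z$.

\begin{prop}\label{prop:brenier}
If $X$ is even and strongly log-concave, then $\E|Z-T(Z)|^2\le n-\E|X|^2$.
\end{prop}

\begin{proof}
The components of $T(Z)$ have mean zero. The Gaussian Poincar\'e inequality, the bound on $\nabla T$, and integration by parts give, in turn,
\[
\E|T(Z)|^2\le\E\tr\big[(\nabla T(Z))^2\big]\le\E\tr\nabla T(Z)=\E\langle Z,T(Z)\rangle.
\]
Expanding $\E|Z-T(Z)|^2$ finishes the proof.
\end{proof}

We next recall two facts about matrices. If $\varphi$ is $C^2$, then $H\mapsto\tr\varphi(H)$ is $C^2$ on symmetric matrices \cite{LS}. In an eigenbasis of $H$, with eigenvalues $\lambda_i$,
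\begin{equation}\label{eq:spectral}
\frac{\mathrm d^2}{\mathrm du^2}\Big|_{u=0}\tr\varphi(H+uS)=\sum_{i,j}\frac{\varphi'(\lambda_i)-\varphi'(\lambda_j)}{\lambda_i-\lambda_j}\,S_{ij}^2.
\end{equation}
Difference quotients at coinciding points are always read as derivatives. For $\varphi(x)=x\log x$, the right-hand side is
\[
\mathcal I(H,S)=\sum_{i,j}L(\lambda_i,\lambda_j)S_{ij}^2,\qquad L(x,y)=\frac{\log x-\log y}{x-y}.
\]
Lieb \cite[Theorem 3]{Lieb} proved that $\mathcal I$ is jointly convex in the positive definite matrix $H$ and the symmetric matrix $S$. Note also that $L$ is decreasing in each variable.

Now let $f$ be a norm with $\E f(Z)=1$. Since $\E|\langle y,Z\rangle|=\sqrt{2/\pi}\,|y|$, the Lipschitz constant of $f$ is at most $\sqrt{\pi/2}$. For positive definite $Q$, put
\[
F(x,Q)=\E f(x+Q^{1/2}Z).
\]
The symbol $\nabla$ will refer to the variable $x$. The function $F$ is smooth, and it solves the heat equation
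\begin{equation}\label{eq:heat}
\frac{\mathrm d}{\mathrm du}\Big|_{u=0}F(x,Q+uS)=\frac12\tr\big(S\,\nabla^2F(x,Q)\big).
\end{equation}
Because $\nabla f$ is bounded, $\nabla F$ and all its derivatives are bounded when $Q$ ranges over a compact set of positive definite matrices. Moreover, $\|\nabla F\|_*\le1$. The Hessian $\nabla^2F$ is positive definite, since $f$ is convex and is not affine on any line. Finally,
\begin{equation}\label{eq:upper}
\nabla^2F(x,Q)\preceq\kappa^{-1/2}I\qquad\text{whenever }Q\succeq\kappa I.
\end{equation}
To see this, write $F(x,Q)=\E\tilde f(x+\sqrt\kappa Z)$, where $\tilde f$ is $\sqrt{\pi/2}$-Lipschitz. For a unit vector $v$, we get $\partial_{vv}F=\kappa^{-1/2}\,\E[\partial_v\tilde f(x+\sqrt\kappa Z)\langle Z,v\rangle]\le\kappa^{-1/2}$.

\begin{prop}\label{prop:fisher}
Let $r,\kappa>0$, $Q\succeq(r+\kappa)I$, and $\Lambda=\kappa^{-1/2}$. Let $\lambda_1,\dots,\lambda_n$ be the eigenvalues of $\nabla^2F(x,Q)$, and let $F_{ijk}$ be the third derivatives of $F(\cdot,Q)$ at $x$ in a corresponding orthonormal eigenbasis. Then, for all $w_1,\dots,w_n\ge0$,
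\[
\frac12\sum_{i,j,k}\min\{w_i,w_j\}\,L(\lambda_i,\lambda_j)F_{ijk}^2\le\frac1r\sum_iw_i\lambda_i\log\frac\Lambda{\lambda_i}.
\]
\end{prop}

\begin{proof}
Keep the eigenbasis at $x$ fixed. Let $J\subseteq\{1,\dots,n\}$ and $\eta>0$. Let $G(y)$ be the $J\times J$ submatrix of $\nabla^2F(y,Q-rI)+\eta I$. By \eqref{eq:upper}, we have $\eta I\preceq G\preceq(\Lambda+\eta)I$.

Write $P_u$ for convolution with the centred Gaussian measure of covariance $uI$, and set $G_u=P_{r-u}G$ and $\Psi(u)=P_u[\tr(G_u\log G_u)](x)$. By \eqref{eq:spectral}, and then by Lieb's theorem and Jensen's inequality,
\[
\Psi'(u)=\frac12\sum_{k=1}^nP_u\big[\mathcal I(G_u,\partial_kG_u)\big](x)\ge\frac12\sum_{k=1}^n\mathcal I\big(G_0(x),\partial_kG_0(x)\big).
\]
Here $G_0(x)$ is diagonal with entries $\lambda_i+\eta$ for $i\in J$, and $\partial_kG_0(x)$ has entries $F_{ijk}$. Also, $\Psi(r)\le\log(\Lambda+\eta)\tr G_0(x)$. Integrating over $[0,r]$ and letting $\eta\to0$, we obtain
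\[
\frac r2\sum_{i,j\in J}\sum_{k=1}^nL(\lambda_i,\lambda_j)F_{ijk}^2\le\sum_{i\in J}\lambda_i\log\frac\Lambda{\lambda_i}.
\]
Apply this with $J=\{i:w_i>v\}$, and integrate over $v>0$.
\end{proof}

Proposition \ref{prop:fisher} weights a pair of eigenvalues by the smaller of two weights. We therefore need a cutoff whose averages are close to its minima. For $0<\kappa\le\frac14$ and $x>0$, define
\[
g(x)=\max\Big\{0,\;1-\kappa\log\big(1+\kappa\log_+\tfrac1x\big)\Big\},\qquad h(x)=\int_0^x(x-v)\frac{g(v)}v\dd v.
\]
The function $g$ is continuous and non-decreasing, and equals $1$ on $[1,\infty)$. It vanishes on $(0,x_0]$, where $x_0=\exp(-(e^{1/\kappa}-1)/\kappa)$. Hence $h$ is non-negative and $C^2$, vanishes on $(0,x_0]$, and satisfies $h''(x)=g(x)/x$.

\begin{prop}\label{prop:cutoff}
For all $x,y>0$ and $0<z\le2$,
\begin{equation}\label{eq:cut1}
xh'(x)-h(x)\ge x\,(g(x)-\kappa),
\end{equation}
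\begin{equation}\label{eq:cut2}
\frac{h'(x)-h'(y)}{x-y}\le\big(\min\{g(x),g(y)\}+\kappa\big)L(x,y)+\kappa L(x,z)+\kappa L(y,z).
\end{equation}
\end{prop}

\begin{proof}
The left-hand side of \eqref{eq:cut1} equals $\int_0^xg(v)\dd v$. For $v\le x$ we have $g(v)\ge g(x)-\kappa\log(x/v)$, and $\int_0^x\log(x/v)\dd v=x$. This proves \eqref{eq:cut1}.

For \eqref{eq:cut2}, we may assume $y<x$. The left-hand side equals $\bar g\,L(x,y)$, where $\bar g\le1$ is the average of $g(e^p)$ over $p\in[\log y,\log x]$. If $y\ge1$, then $\bar g=g(y)$ and we are done. So let $y<1$.

Suppose first that $x\le e^{1/\kappa}$. Put $q=1-\kappa p$ and $q_0=1-\kappa\log y$. As $p$ runs through $[\log y,\log x]$, the variable $q$ runs through an interval $[q_1,q_0]$ with $q_1\ge0$, and
\[
g(e^p)-g(y)\le\kappa\log(q_0/q).
\]
The function $q\mapsto\log(q_0/q)$ is decreasing, so its average over $[q_1,q_0]$ is at most its average over $[0,q_0]$, which is $1$. Thus $\bar g\le g(y)+\kappa$.

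Suppose instead that $x>e^{1/\kappa}$. Since $y<1$ and $z\le2$,
\[
\frac{L(x,y)}{L(y,z)}\le\frac{L(x,y)}{L(y,2)}=\frac{\log(x/y)}{\log(2/y)}\cdot\frac{2-y}{x-y}\le\frac{\log x}{\log2}\cdot\frac2x\le\frac3\kappa\,e^{-1/\kappa}\le\kappa.
\]
The last step uses $\kappa\le\frac14$. Thus $\bar g\,L(x,y)\le\kappa L(y,z)$.
\end{proof}

\section{Proof of the main results}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:coupling}]
By homogeneity, we may assume $M=1$. Set
\[
\kappa=\frac{\eps^3}8,\qquad\alpha=1+\eps,\qquad\Lambda=\kappa^{-1/2},\qquad\ell=\log(\Lambda n),
\]
and let $g,h,x_0$ correspond to this $\kappa$. We use the moving threshold
\[
\tau_s=\frac{e^{\alpha\ell s}}{x_0\,n},\qquad0\le s\le t.
\]

We first construct the coupling. Let $\chi:\R\to[0,1]$ be a Lipschitz function equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Let $B$ be a standard Brownian motion in $\R^n$, and consider the system
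\[
\mathrm dY_s=C_s\dd B_s,\qquad\mathrm dQ_s=-C_s^2\dd s,\qquad C_s=\chi\big(\nabla^2F(Y_s,Q_s)/\tau_s\big),
\]
with $Y_0=0$ and $Q_0=I$. A Lipschitz function acts on symmetric matrices as a Lipschitz map in the Hilbert--Schmidt norm. So the coefficients are bounded and Lipschitz on $\R^n\times\{\eps I\preceq Q\preceq I\}$. Extend them by composing with the nearest point projection onto this convex set. The resulting system has a unique strong solution on $[0,t]$. Since $0\preceq C_s\preceq I$, the solution satisfies $(1-s)I\preceq Q_s\preceq I$, and so it never leaves the set.

Put $\xi_s=\nabla F(Y_s,Q_s)$ and $H_s=\nabla^2F(Y_s,Q_s)$. By \eqref{eq:heat} and It\^o's formula, these are bounded martingales, with
\[
\mathrm d\xi_s=H_sC_s\dd B_s,\qquad\mathrm dH_s=\sum_k\partial_k\nabla^2F(Y_s,Q_s)\,(C_s\dd B_s)_k.
\]
We have $\xi_0=0$ because $f$ is even. Integration by parts and \eqref{eq:position} give $H_0=I/n$. In particular, $\E\tr H_s=1$ for all $s$. The coupling will be
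\[
(Z,\xi)=(B_t/\sqrt t,\;\xi_t).
\]

Let $\lambda_i$ denote the eigenvalues of $H_s$, and write $x_i=\lambda_i/\tau_s$, $g_i=g(x_i)$, and $c_i=\chi(x_i)$. Define $m_s=\E\sum_ig_i\lambda_i$. We claim that
\begin{equation}\label{eq:claim}
\int_0^tm_s\dd s\le\eps t.
\end{equation}

To prove this, consider the potential $\Phi_s=\tau_s\tr h(H_s/\tau_s)$. It is non-negative, and $\Phi_0=0$ because $H_0/\tau_0=x_0I$. By It\^o's formula and \eqref{eq:spectral}, it is the sum of a martingale and $\int_0^s(D_1+D_2)$, where, in an eigenbasis of $H_s$,
\[
D_1=-\alpha\ell\,\tau_s\sum_i\big(x_ih'(x_i)-h(x_i)\big),\qquad
D_2=\frac1{2\tau_s}\sum_{i,j,k}c_k^2\,\frac{h'(x_i)-h'(x_j)}{x_i-x_j}\,F_{ijk}^2.
\]
Inequality \eqref{eq:cut1} gives
\begin{equation}\label{eq:D1}
\E D_1\le-\alpha\ell\,(m_s-\kappa).
\end{equation}

In $D_2$, only the indices $k$ with $x_k\le2$ contribute. For these we apply \eqref{eq:cut2} with $z=x_k$. Since $L(x_i,x_j)=\tau_sL(\lambda_i,\lambda_j)$ and $c_k\le1$, we obtain
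\begin{align*}
D_2&\le\frac12\sum_{i,j,k}\Big[\big(\min\{g_i,g_j\}+\kappa\big)L(\lambda_i,\lambda_j)+\kappa L(\lambda_i,\lambda_k)+\kappa L(\lambda_j,\lambda_k)\Big]F_{ijk}^2\\
&=\frac12\sum_{i,j,k}\big(\min\{g_i,g_j\}+3\kappa\big)L(\lambda_i,\lambda_j)F_{ijk}^2.
\end{align*}
The equality holds because $F_{ijk}$ is symmetric in all three indices. Proposition \ref{prop:fisher}, with $r=1-\kappa-s$ and $w_i=g_i+3\kappa$, now yields
\[
D_2\le\frac1{1-\kappa-s}\sum_i(g_i+3\kappa)\,\lambda_i\log\frac\Lambda{\lambda_i}.
\]
If $g_i>0$, then $\lambda_i>x_0\tau_s$, and so $\log(\Lambda/\lambda_i)\le\ell(1-\alpha s)$. Moreover, $\lambda\mapsto\lambda\log(\Lambda/\lambda)$ is concave and $\E\sum_i\lambda_i=1$, so that $\E\sum_i\lambda_i\log(\Lambda/\lambda_i)\le\ell$. Therefore,
\begin{equation}\label{eq:D2}
\E D_2\le\ell\,\frac{(1-\alpha s)m_s+3\kappa}{1-\kappa-s}\le\ell\Big(\frac{m_s}{1-\kappa}+\frac{3\kappa}{1-\kappa-t}\Big),
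\end{equation}
where the second inequality uses $\alpha(1-\kappa)\ge1$.

Add \eqref{eq:D1} and \eqref{eq:D2}, integrate over $[0,t]$, and use $\E\Phi_t\ge0=\Phi_0$. After dividing by $\ell$, we arrive at
\[
\Big(\alpha-\frac1{1-\kappa}\Big)\int_0^tm_s\dd s\le\kappa t\Big(\alpha+\frac3{1-\kappa-t}\Big).
\]
Since $\kappa\le\eps/32$ and $t\le1-\eps$, the bracket on the left is at least $15\eps/16$, and the bracket on the right is at most $4/\eps$. Hence $\int_0^tm_s\dd s\le\frac8{15}\eps t$, which proves \eqref{eq:claim}.

It remains to check the properties of the coupling. We have $\|\xi_t\|_*\le1$ by construction. If $c_i<1$, then $x_i>1$ and $g_i=1$, so $c_i\ge1-g_i$ in all cases. By \eqref{eq:claim},
\[
\E\langle\xi_t,B_t\rangle=\int_0^t\E\sum_ic_i\lambda_i\dd s\ge\int_0^t(1-m_s)\dd s\ge(1-\eps)t.
\]
Finally, $c_i^2\lambda_i\le2\tau_s$ and $\alpha t<1$, so
\[
\E|\xi_t|^2=\int_0^t\E\sum_ic_i^2\lambda_i^2\dd s\le2t\tau_t\le\frac{2\Lambda}{x_0}\,t\,n^{\alpha t-1}.
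\]
The theorem follows with $A_\eps=2\Lambda/x_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:slc}]
Put $\eta=\eps/10$ and $\sqrt t=\delta/(1-2\eta)$. Then $t\le1-\eta$, and
\[
(1+\eta)t\le\frac{1+\eta}{1-4\eta}\,\delta^2\le(1+\eps)\delta^2.
\]
Take $(Z,\xi)$ from Theorem \ref{thm:coupling}, with $\eta$ in place of $\eps$. Realise $X$ as $T(Z)$, where $T$ is the Brenier map, so that $X$ and $\xi$ share the source $Z$. Since $\|\xi\|_*\le1$,
\begin{align*}
(1-2\eta)\sqrt t\,M\ge\E\|X\|&\ge\E\langle\xi,Z\rangle-\E\langle\xi,Z-T(Z)\rangle\\
&\ge(1-\eta)\sqrt t\,M-\big(\E|\xi|^2\big)^{1/2}\big(\E|Z-T(Z)|^2\big)^{1/2}.
\end{align*}
Combining this with Proposition \ref{prop:brenier} and the bound on $\E|\xi|^2$, we get
\[
n-\E|X|^2\ge\E|Z-T(Z)|^2\ge\frac{\eta^2}{A_\eta}\,n^{1-(1+\eta)t}\ge\frac{\eta^2}{A_\eta}\,n^{1-(1+\eps)\delta^2}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
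Let $K$ be the unit ball of the norm, and let $X_r$ be distributed as $Z$ conditioned on $Z\in rK$. Differentiating the identity $\gamma(rK)=(2\pi)^{-n/2}r^n\int_Ke^{-r^2|x|^2/2}\dd x$ gives
\[
r\frac{\mathrm d}{\mathrm dr}\log\gamma(rK)=n-\E|X_r|^2.
\]
The vector $X_r$ is even and strongly log-concave, and $\|X_r\|\le r$. So for $r\le\delta M$, Theorem \ref{thm:slc} bounds the right-hand side below by $d$. Integrating from $u\delta M$ to $\delta M$ proves \eqref{eq:decay}.

For \eqref{eq:main}, apply \eqref{eq:decay} with $\eps/4$ in place of $\eps$, with $(1+\eps/4)\delta\le1-\eps/4$ in place of $\delta$, and with $u=(1+\eps/4)^{-1}$. Since $(1+\eps/4)^3\le1+\eps$, this gives \eqref{eq:main} after decreasing $c_\eps$. Decreasing $c_\eps$ does not affect \eqref{eq:decay}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:sharp}]
Let $v_1,\dots,v_n$ be the rows of $A$, and let $M=\E\max_i|\langle v_i,Z\rangle|$. Note that $|v_i|\le2M$. Put $y=1/(1+\delta^2)$ and $k=\lceil n^y\rceil$, which is less than $n$ for large $n$.

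Select $k$ rows one after another, each as far as possible from the span of those already selected. Let $E$ be their span, and let $\sigma=\max_i\operatorname{dist}(v_i,E)$. For a selected row $v$, the conditional distribution of $\langle v,Z\rangle$ given the earlier ones is Gaussian with variance at least $\sigma^2$. It therefore gives $[-u,u]$ probability at most $\prob\{\sigma|Z_1|\le u\}$. It follows that
\[
M\ge\sigma\,\E\max_{j\le k}|Z_j|=(1-o(1))\,\sigma\sqrt{2y\log n}.
\]
The two events
\[
\Big\{|P_EZ|\le\frac1{\log n}\Big\},\qquad\Big\{\max_i|\langle v_i,P_{E^\perp}Z\rangle|\le\Big(\delta-\frac2{\log n}\Big)M\Big\}
\]
are independent, and together they imply $\|AZ\|_\infty\le\delta M$. The first has probability at least $\exp(-Ck\log n)$. By \v Sid\'ak's inequality \cite{Sid}, the Gaussian measure of an intersection of symmetric slabs is at least the product of their measures. So the second has probability at least $(1-n^{-y\delta^2+o(1)})^n$. Since $1-y\delta^2=y$, both probabilities are at least $\exp(-n^{y+o(1)})$.
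\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:sections}]
We use Milman's form of Dvoretzky's theorem \cite[Chapter 5]{AGM}. Let $N$ be a norm with $N\le\rho|\cdot|$, and put $k_*=(\E N(Z)/\rho)^2$. Then a random subspace of dimension at most $c(\eps)k_*$ satisfies $N(x)\ge(1-\eps)\,\E N(Z)\,|x|/\sqrt n$ for all its points, with probability at least $1-2e^{-c(\eps)k_*}$.

Choose $\eps\in(0,\frac12]$, $t\le1-\eps$, and $\theta'$ such that $\beta<(1-\eps)^2\sqrt t$ and $(1+\eps)t<\theta'<\theta$. Put $\rho=Mn^{(\theta'-1)/2}$ and
\[
N(x)=\max\{\langle y,x\rangle:\|y\|_*\le1,\ |y|\le\rho\}.
\]
Then $N\le\|\cdot\|$ and $N\le\rho|\cdot|$. Let $(Z,\xi)$ be given by Theorem \ref{thm:coupling}. By Markov's inequality, $\prob\{|\xi|>\rho\}\le A_\eps n^{(1+\eps)t-\theta'}=o(1)$. By the Poincar\'e inequality, $\E\|Z\|^2\le3M^2$. Hence
\[
\E N(Z)\ge\E\langle\xi,Z\rangle-\E\big[\|Z\|\mathbf 1_{\{|\xi|>\rho\}}\big]\ge\big((1-\eps)\sqrt t-o(1)\big)M.
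\]
In particular, $k_*\ge\beta^2n^{1-\theta'}$ for large $n$, and this exceeds $n^{1-\theta}/c(\eps)$ once $n$ is large enough. Milman's theorem, applied to $N$, completes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AL} G.~Aishwarya and D.~Li, \emph{Entropic and functional forms of the dimensional Brunn--Minkowski inequality in Gauss space}, arXiv preprint, 2025.

\bibitem{AGM} S.~Artstein-Avidan, A.~Giannopoulos, and V.~D. Milman, \emph{Asymptotic geometric analysis, Part I}, American Mathematical Society, 2015.

\bibitem{BGL} D.~Bakry, I.~Gentil, and M.~Ledoux, \emph{Analysis and geometry of Markov diffusion operators}, Springer, 2014.

\bibitem{Caf} L.~A. Caffarelli, \emph{Monotonicity properties of optimal transportation and the FKG and related inequalities}, Comm. Math. Phys. \textbf{214} (2000).

\bibitem{CT} R.~Y. Chen and J.~A. Tropp, \emph{Subadditivity of matrix $\varphi$-entropy and concentration of random matrices}, Electron. J. Probab. \textbf{19} (2014).

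\bibitem{Chen} Y.~Chen, \emph{An almost constant lower bound of the isoperimetric coefficient in the KLS conjecture}, Geom. Funct. Anal. \textbf{31} (2021).

\bibitem{Eld} R.~Eldan, \emph{Thin shell implies spectral gap up to polylog via a stochastic localization scheme}, Geom. Funct. Anal. \textbf{23} (2013).

\bibitem{GM} A.~Giannopoulos and V.~D. Milman, \emph{Extremal problems and isotropic positions of convex bodies}, Israel J. Math. \textbf{117} (2000).

\bibitem{Guan} Q.~Guan, \emph{A note on Bourgain's slicing problem}, arXiv:2412.09075.

\bibitem{KV} B.~Klartag and R.~Vershynin, \emph{Small ball probability and Dvoretzky's theorem}, Israel J. Math. \textbf{157} (2007).

\bibitem{LO} R.~Lata\l a and K.~Oleszkiewicz, \emph{Small ball probability estimates in terms of width}, Studia Math. \textbf{169} (2005).

\bibitem{LS} A.~S. Lewis and H.~S. Sendov, \emph{Twice differentiable spectral functions}, SIAM J. Matrix Anal. Appl. \textbf{23} (2001).

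\bibitem{Lieb} E.~H. Lieb, \emph{Convex trace functions and the Wigner--Yanase--Dyson conjecture}, Adv. Math. \textbf{11} (1973).

\bibitem{LM} S.~Lovett and R.~Meka, \emph{Constructive discrepancy minimization by walking on the edges}, SIAM J. Comput. \textbf{44} (2015).

\bibitem{Mou} J.~Mourtada, \emph{Quantitative characterization of Gaussian small ball probabilities}, arXiv:2611.17071.

\bibitem{PP} G.~Paouris and R.~Pathak, \emph{Optimal mean width and metric entropy estimates for convex bodies}, arXiv:2607.29522.

\bibitem{PTV} G.~Paouris, K.~Tikhomirov, and P.~Valettas, \emph{Hypercontractivity and lower deviation estimates in normed spaces}, Ann. Probab. \textbf{50} (2022).

\bibitem{PV} G.~Paouris and P.~Valettas, \emph{A Gaussian small deviation inequality for convex functions}, Ann. Probab. \textbf{46} (2018).

\bibitem{Sid} Z.~\v Sid\'ak, \emph{Rectangular confidence regions for the means of multivariate normal distributions}, J. Amer. Statist. Assoc. \textbf{62} (1967).

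\bibitem{Tal} M.~Talagrand, \emph{Transportation cost for Gaussian and other product measures}, Geom. Funct. Anal. \textbf{6} (1996).

\end{thebibliography}

\end{document}
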